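\documentclass{article}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent \emph{Proof. }}{\hfill $\square$\medskip}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\Sp}{\operatorname{Sp}}

\title{Discrete Spectra that Interval Exchanges Miss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Interval exchanges are known to realize, up to measurable isomorphism, various ergodic transformations with discrete spectrum.
We show that they do not realize all of them.
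More precisely, almost no translation of the $d$-dimensional torus is a measurable factor of an exchange of $d$ intervals or fewer, whatever the invariant measure.
It follows that almost every translation of the infinite-dimensional torus is a factor of no interval exchange at all.
It is a factor of no minimal \emph{dendric shift} either.
Exceptional translations do exist: we give an exchange of three intervals with infinitely many rationally independent eigenvalues.
\end{abstract}

\medskip
{\small
\parbox{0.92\textwidth}{
{\bf Keywords:} dendric shift, discrete spectrum, Hausdorff measure, interval exchange, measurable eigenvalue, Rauzy graph, realization problem, toral translation.}}

\section{Introduction}

An exchange of two intervals is a rotation of the circle, and every rotation is obtained in this way.
With more intervals, eigenvalues become rare: almost every irreducible interval exchange which is not a rotation is weakly mixing \cite{AF}.
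Veech asked whether non-trivial interval exchanges could have irrational eigenvalues, or even discrete spectrum \cite{Ve84}, and they can.
Ferenczi, Holton and Zamboni built non-trivial exchanges of three intervals isomorphic to irrational rotations \cite{FHZ} (see also \cite{GP,FZ11}).
Arnoux found an interval exchange which factors onto a translation of the two-dimensional torus \cite{Ar}, and this example belongs to an uncountable family \cite{ACFH}.\\

These examples lead to the following realization problem: \emph{is every ergodic transformation with discrete spectrum measurably isomorphic to an interval exchange?}
With countably many intervals there is no obstruction at all \cite{AOW}.
With finitely many, the classical restrictions are zero entropy, finite rank and the absence of mixing \cite{Ka}.
None of them applies here, since an ergodic transformation with discrete spectrum is rigid and has rank one \cite{dJ}.
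Chaika proved that a given ergodic transformation is disjoint from almost every interval exchange \cite{Ch}, but this says nothing about the remaining ones, among which all the above examples lie.
To our knowledge, no discrete spectrum had so far been excluded.\\

In this paper, we answer the question in the negative, in a quantitative form: for almost every $\alpha$ in the $d$-dimensional torus, an interval exchange which has the translation by $\alpha$ as a measurable factor has \emph{at least $d+1$ intervals}.\\

Bounds of this kind are known in the topological setting.
The coding of a minimal exchange of $m$ intervals has at most $m-1$ independent irrational \emph{continuous} eigenvalues (see \cite{BDM}, and \cite{BCE} for recent results), and a natural coding of a minimal translation of the $d$-dimensional torus needs $d+1$ letters \cite{BB}.
These results rest on linear algebra and hold without exception.
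No such argument is available for measurable eigenvalues, since three intervals can already carry infinitely many independent ones (Th.\ \ref{th:example}).\\

We use a counting argument instead.
The words of length $N$ produced by a system locate each of its prominent eigenvalues, up to a bounded number of choices, with an error $o(1/N)$.
Exchanges of $m$ intervals produce only $O(N^m)$ different sets of words of length $N$, whereas the $d$-dimensional torus has $N^d$ cells of size $1/N$.
For $m=2$, this count is the classical link between Sturmian words and Farey fractions \cite{Mi}; the words produced by three intervals are counted in \cite{AFMP}.\\

The argument also applies to dendric shifts, introduced in \cite{BDD} under the name of tree sets.
They include the codings of regular interval exchanges as well as Arnoux--Rauzy shifts, and they provide symbolic models of almost every translation of the two-dimensional torus \cite{BST}.\\

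The paper is organized as follows.
Sec.\ \ref{sec:systems} defines the systems under study and shows that their eigenvalues can be read on single orbits.
Sec.\ \ref{sec:peaks} bounds the size of the set of tuples of eigenvalues of any family of systems with polynomially many languages (Th.\ \ref{th:cover}).
Sec.\ \ref{sec:count} counts the languages of interval exchanges and of dendric shifts.
Sec.\ \ref{sec:main} derives the main results (Th.\ \ref{th:main} and \ref{th:infinite}) and then builds the exceptional example.
Sec.\ \ref{sec:remarks} discusses what remains open.

\section*{Notation}

We write $\T=\R/\Z$ and $e(t)=\exp(2i\pi t)$.
The torus $\T^d$ carries the sup metric and the Haar measure, and $\T^\N$ carries the product topology and the product measure.
Elements $\alpha_1,\alpha_2,\ldots$ of $\T$ are \emph{independent} if no non-trivial finite integer combination of them vanishes in $\T$.
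The $\gamma$-dimensional Hausdorff outer measure is denoted by $\mathcal{H}^\gamma$.
For a vector $z$, we denote by $|z|$ the sum of the absolute values of its entries and by $\|z\|$ their maximum.
Words and sequences are written over the alphabet $\{1,\ldots,m\}$, and their positions are numbered from $0$.
A \emph{subword} is a block of consecutive letters; we keep the term \emph{factor} for dynamical systems.

\section{Systems and their eigenvalues}
\label{sec:systems}

We first recall the two classes of systems we deal with.

\begin{definition}\label{def:iet}
Let $\pi$ be a permutation of $\{1,\ldots,m\}$ and let $\lambda\in\R^m$ have positive entries.
Cut $[0,|\lambda|)$, from left to right, into half-open intervals $I_1,\ldots,I_m$ of lengths $\lambda_1,\ldots,\lambda_m$.
The \emph{interval exchange} $T_{\pi,\lambda}$ is the bijection of $[0,|\lambda|)$ which rearranges these intervals, by translations, in the order given by $\pi$.
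\end{definition}

The permutation $\pi$ is arbitrary, so that an exchange of fewer than $m$ intervals is also an exchange of $m$ intervals.
The \emph{coding} of a point $y$ under $T=T_{\pi,\lambda}$ is the sequence $x$ defined by $T^ny\in I_{x_n}$ for $n\geq 0$.
The points whose coding begins with a given word $w$ form a half-open interval, the \emph{cylinder} $I_w$.
We denote by $\Lang_N(T)$ the set of words of length $N$ whose cylinder is non-empty.
These cylinders are separated by the preimages, of order less than $N$, of the $m-1$ division points.
Hence:
\begin{equation}\label{eq:complexity}
\#\Lang_N(T)\leq (m-1)N+1.
\end{equation}
The permutation $\pi$ is \emph{irreducible} if it preserves no set $\{1,\ldots,k\}$ with $0<k<m$.
By a theorem of Keane \cite{Ke}, if $\pi$ is irreducible and the entries of $\lambda$ are linearly independent over $\Q$, with $m\geq 2$, then $T$ is minimal and the orbits of the division points are infinite and distinct.
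Equality then holds in \eqref{eq:complexity} for every $N$.\\

Let now $T$ be the shift map on a two-sided subshift, and let $\Lang_N(T)$ be the set of subwords of length $N$ of its elements.
The \emph{extension graph} of such a subword $v$ is the bipartite graph whose left vertices are the subwords $av$, whose right vertices are the subwords $vb$, with $a$ and $b$ being letters, and where $av$ is joined to $vb$ if $avb$ is a subword.

\begin{definition}\label{def:dendric}
A subshift is \emph{dendric} if the extension graph of each of its subwords, including the empty one, is a tree.
\end{definition}

A dendric shift in which exactly $m$ letters occur satisfies \eqref{eq:complexity} with equality \cite{BDD}.
The coding of one of its points is the sequence of its letters of non-negative index, and cylinders are defined as above.
In what follows, a \emph{system} is either an interval exchange or a minimal dendric shift.

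\begin{definition}\label{def:spectrum}
For a system $T$, we denote by $\Sp(T)$ the set of irrational $\beta\in\T$ for which there are a $T$-invariant Borel probability measure $\mu$ and a non-zero $f\in L^2(\mu)$ such that $f\circ T=e(\beta)f$.
\end{definition}

Note that $\mu$ may depend on $\beta$.
If $\alpha\in\T^d$ has irrational entries and if the translation by $\alpha$ is a measurable factor of $T$ for some invariant measure, then $\alpha\in\Sp(T)^d$.\\

In order to get rid of measures, we read eigenvalues on single orbits.
For a sequence $x$ and a word $u$, let $\chi_n(x,u)$ be equal to $1$ if $u$ occurs in $x$ at position $n$, and to $0$ otherwise.
We use the same notation if $x$ is a finite word.
Whenever the limit exists, we set:
$$
c_u(x,\beta)=\lim_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\chi_n(x,u)\,e(-n\beta).
$$

\begin{proposition}\label{prop:orbit}
If $\beta\in\Sp(T)$, then there are a word $u$ and a coding $x$ of a point under $T$ such that $c_u(x,\beta)$ exists and is non-zero.
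\end{proposition}

\begin{proof}
Let $\mu$ and $f$ be as in Def.\ \ref{def:spectrum}.
We first show that $f$ is not orthogonal to all the indicator functions of cylinders.
For a subshift, this holds because these functions and their shifts span a dense subspace of $L^2(\mu)$, while shifting only multiplies the scalar product with $f$ by a non-zero constant.

For an interval exchange, $f$ vanishes almost everywhere on the periodic points, since $\beta$ is irrational.
Let $y$ be any point, and let $J$ be the intersection of the cylinders containing $y$.
Every power of $T$ acts on the interval $J$ as a translation.
If $J$ has positive length, then $T^nJ$ meets $J$ for some $n\geq 1$.
The coding of $y$ then has period $n$, so that $T^nJ\subset J$ and $T^ny=y$.
Thus, the cylinders containing a non-periodic point shrink to this point.
On the set of non-periodic points, any continuous function on $[0,|\lambda|]$ is therefore a bounded pointwise limit of combinations of indicator functions of cylinders.
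As $f$ is not orthogonal to all continuous functions, the claim follows.

Let then $g$ be the indicator function of the cylinder of a word $u$, with $\int g\bar f\,d\mu\neq 0$.
By the Birkhoff theorem, applied to the product of $T$ and of the rotation by $\beta$, the averages $\frac1N\sum_{n<N}e(-n\beta)\,g\circ T^n$ converge $\mu$-almost everywhere.
They are bounded, and their scalar product with $f$ is equal to $\int g\bar f\,d\mu$ for every $N$.
Their limit is thus non-zero at some point.
\end{proof}

\section{Locating eigenvalues}
\label{sec:peaks}

We show here that one word of length $O(L)$ leaves room for only boundedly many prominent eigenvalues, and that it locates them much more precisely than $1/L$.

\subsection{Peaks}

For a block $a=(a_0,\ldots,a_{L-1})\in\{0,1\}^L$, with $L\geq 2$, we set:
$$
F_a(\beta)=\frac1L\left|\sum_{n=0}^{L-1}a_n\,e(-n\beta)\right|.
$$

\begin{definition}\label{def:peak}
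Let $\delta$ and $\eta$ be in $(0,1)$.
A point $\beta\in\T$ is a \emph{$(\delta,\eta)$-peak} of $a$ if $F_a(\beta)\geq\delta$ and if $F_a(\beta+t/L)<F_a(\beta)$ whenever $\eta\leq|t|\leq 1$.
\end{definition}

The point of the next lemma is that the number of intervals does not depend on $\eta$.

\begin{lemma}\label{lem:few_peaks}
The $(\delta,\eta)$-peaks of a block of length $L$ are covered by at most $2\delta^{-2}$ intervals of length $2\eta/L$.
\end{lemma}

\begin{proof}
Take a maximal set $\{\beta_1,\ldots,\beta_R\}$ of peaks at mutual distances greater than $1/L$.
The large sieve inequality \cite{MV} states that points $\beta_r$ at mutual distances at least $\Delta$ satisfy:
$$
\sum_r\left|\sum_{n=0}^{L-1}a_n\,e(-n\beta_r)\right|^2\leq (L+\Delta^{-1})\sum_{n=0}^{L-1}|a_n|^2.
$$
With $\Delta=1/L$, this gives $R\delta^2L^2\leq 2L^2$.
By maximality, any peak $\beta$ is at distance at most $1/L$ from some $\beta_r$.
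This distance is in fact less than $\eta/L$, for otherwise each of $F_a(\beta)$ and $F_a(\beta_r)$ would be smaller than the other.
\end{proof}

\begin{lemma}\label{lem:is_peak}
Assume that $c=c_u(x,\beta)$ exists and that $|c|>\delta$.
Let $\eta\in(0,1)$.
Then, for all large enough $L$ and for every $s\in\{0,\ldots,L-1\}$, $\beta$ is a $(\delta,\eta)$-peak of the block $a=(\chi_{s+n}(x,u))_{0\leq n<L}$.
\end{lemma}

\begin{proof}
Write $\chi_n(x,u)\,e(-n\beta)=c+r_n$.
By assumption:
$$
\max_{M\leq 2L}\left|\sum_{n<M}r_n\right|=o(L).
$$
For $|t|\leq 1$, the sequence $(e(-nt/L))_{0\leq n<L}$ has total variation at most $2\pi$.
Summation by parts thus gives $\sum_{n<L}r_{s+n}\,e(-nt/L)=o(L)$, uniformly in $s$ and $t$.
With the same uniformity, we get:
$$
F_a(\beta+t/L)=|c|\left|\int_0^1e(-ty)\,dy\right|+o(1).
$$
The modulus of this integral is $1$ for $t=0$, and it is at most $\sin(\pi\eta)/(\pi\eta)<1$ for $\eta\leq|t|\leq 1$.
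\end{proof}

\subsection{Families with few languages}

\begin{definition}\label{def:exponent}
A family $\mathfrak{T}$ of systems over a common alphabet has \emph{exponent} $\gamma>0$ if there is an integer $C$ with the following property.
For every $N\geq 2$, there is a set $\mathcal{W}_N$ of at most $CN^\gamma$ words, each of length at most $CN$, such that for every $T\in\mathfrak{T}$, some word of $\mathcal{W}_N$ contains all the elements of $\Lang_N(T)$ as subwords.
\end{definition}

The words of $\mathcal{W}_N$ need not themselves be produced by any system of the family.

\begin{theorem}\label{th:cover}
Let $\mathfrak{T}$ have exponent $\gamma$, let $d\geq 1$, and let
$$
E=\bigcup_{T\in\mathfrak{T}}\Sp(T)^d\subset\T^d.
$$
Then $\mathcal{H}^\gamma(E)=0$, and $E$ is a countable union of sets of upper box dimension at most $\gamma$.
\end{theorem}

\begin{proof}
Fix words $u_1,\ldots,u_d$ and a rational $\delta\in(0,1)$.
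Let $E'$ be the set of $\alpha\in\T^d$ for which there are $T\in\mathfrak{T}$ and codings $x^{(1)},\ldots,x^{(d)}$ under $T$ such that $|c_{u_j}(x^{(j)},\alpha_j)|>\delta$ for every $j$.
By Prop.\ \ref{prop:orbit}, $E$ is covered by countably many such sets, so that it suffices to prove both statements for $E'$.

Fix $\eta\in(0,1)$.
For $L\geq 2$ and $W\in\mathcal{W}_{3L}$, let $B_j(W)$ be the set of points which are a $(\delta,\eta)$-peak of one of the blocks
$$
(\chi_{iL+n}(W,u_j))_{0\leq n<L},\qquad 0\leq i<3C,
$$
and let
$$
B_L=\bigcup_{W\in\mathcal{W}_{3L}}B_1(W)\times\cdots\times B_d(W).
$$
By Lem.\ \ref{lem:few_peaks}, $B_L$ is covered by $KL^\gamma$ cubes of side $2\eta/L$, where the constant $K=3^\gamma C(6C\delta^{-2})^d$ depends neither on $L$ nor on $\eta$.

Let us check that each $\alpha\in E'$ belongs to $B_L$ for all large $L$.
Take $T$ and the $x^{(j)}$ as above, assume that $L$ exceeds the length of each $u_j$, and let $W\in\mathcal{W}_{3L}$ contain all the words of $\Lang_{3L}(T)$.
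For a given $j$, the prefix of length $3L$ of $x^{(j)}$ occurs in $W$, say at position $p$.
Choose $i$ such that $s=iL-p$ lies in $\{0,\ldots,L-1\}$.
Then $i<3C$, and $\chi_{iL+n}(W,u_j)=\chi_{s+n}(x^{(j)},u_j)$ for $0\leq n<L$.
If $L$ is large enough, Lem.\ \ref{lem:is_peak} yields $\alpha_j\in B_j(W)$ for every $j$.

Hence, $E'$ is included in the increasing union of the sets $A_k=\bigcap_{L\geq k}B_L$.
The above coverings show that $A_k$ has upper box dimension at most $\gamma$ and that $\mathcal{H}^\gamma(A_k)\leq K(2\eta)^\gamma$.
Since $\mathcal{H}^\gamma$ is Borel regular, it is continuous along increasing sequences of arbitrary sets.
Thus $\mathcal{H}^\gamma(E')\leq K(2\eta)^\gamma$, and we conclude by letting $\eta$ go to $0$.
\end{proof}

\section{Counting languages}
\label{sec:count}

In this section, we find exponents for interval exchanges and for dendric shifts.
In both cases, we work with Rauzy graphs.

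\subsection{Rauzy graphs}

Let $T$ be a minimal system over $m\geq 2$ letters for which equality holds in \eqref{eq:complexity} for every $N$.
Its \emph{Rauzy graph} $G_N$ has vertex set $\Lang_{N-1}(T)$ and edge set $\Lang_N(T)$, with each edge going from its prefix to its suffix.
It is determined by $\Lang_N(T)$, it is strongly connected by minimality, and it has at most $mN$ vertices.
A \emph{circulation} is a real function on the edges whose incoming and outgoing sums are equal at each vertex.
Since $G_N$ has $m-1$ more edges than vertices, circulations form a vector space of dimension $m$.
As in any strongly connected graph, this space is spanned by the indicator functions of simple directed cycles.

\begin{lemma}\label{lem:one_word}
There is a word of length at most $(m^2+1)N$, depending only on $\Lang_N(T)$, which contains all the elements of $\Lang_N(T)$.
\end{lemma}

\begin{proof}
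Choose simple directed cycles one after the other, each through an edge which is not yet covered, until all the edges are covered.
Their indicator functions are linearly independent, so that there are at most $m$ of them.
Together, they form a connected Eulerian multigraph with at most $m^2N$ edges.
The word spelled by an Eulerian circuit is suitable.
\end{proof}

\subsection{Interval exchanges}

Fix an irreducible permutation $\pi$ of $m\geq 2$ letters and an integer $N\geq 2$.
We say that a set of words $\Lang$ is \emph{regular} if $\Lang=\Lang_N(T_{\pi,\lambda^0})$ for some $\lambda^0$ whose entries are linearly independent over $\Q$.
Its \emph{cell} is the set $D(\Lang)$ of positive vectors $\lambda$ such that $\Lang\subset\Lang_N(T_{\pi,\lambda})$.
By \eqref{eq:complexity}, this inclusion is an equality, so that distinct regular sets have disjoint cells.

A cylinder is a finite intersection of half-open intervals whose endpoints depend linearly on $\lambda$.
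For a given word, having a non-empty cylinder is thus an open condition on $\lambda$.
This has two consequences: cells are open, and $\Lang_N(T_{\pi,\lambda})$ is included in a regular set for \emph{every} positive $\lambda$.

For a circulation $\nu$ on the Rauzy graph of a regular set $\Lang$, let $\Phi(\nu)\in\R^m$ be the vector whose $a$-th entry is the sum of the $\nu(w)$ over the words $w$ beginning with the letter $a$.
The following lemma is a finite form of the usual way to recover an interval exchange from its language (see, \emph{e.g.}, \cite{FZ08}).

\begin{lemma}\label{lem:cell}
If the circulation $\nu$ is positive on every edge, then $\Phi(\nu)\in D(\Lang)$.
\end{lemma}

\begin{proof}
Let $T_0=T_{\pi,\lambda^0}$ produce $\Lang$, and let $I_w$ denote its cylinders.
The intervals $I_w$, for $w\in\Lang$, form a partition, and so do the intervals $T_0I_w$.
Reading these partitions from left to right gives two orders $\prec$ and $\prec'$ on $\Lang$.
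Let $\lambda=\Phi(\nu)$ and $T=T_{\pi,\lambda}$.
Cut $[0,|\lambda|)$ into intervals $J_w$ of length $\nu(w)$ arranged according to $\prec$, and also into intervals $J'_w$ of length $\nu(w)$ arranged according to $\prec'$.

The words with a given first letter are consecutive in both orders, and the two orders agree on them.
These groups of words are arranged in the natural order for $\prec$, and in the order given by $\pi$ for $\prec'$.
Hence $TJ_w=J'_w$ for every $w$.

Let now $v$ be a vertex of the Rauzy graph.
The interval $I_v$ is the union of the $I_w$ over the words $w$ with prefix $v$, and also the union of the $T_0I_w$ over the words $w$ with suffix $v$.
Therefore, the words with prefix $v$ are consecutive for $\prec$, the words with suffix $v$ are consecutive for $\prec'$, and in both cases the groups come in the order of the intervals $I_v$.
Since $\nu$ is a circulation, the two groups attached to $v$ have the same total length.
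It follows that the $J_w$ with prefix $v$ and the $J'_w$ with suffix $v$ have the same union.

Thus, if $y\in J_w$, then $Ty\in J_{w'}$ for some $w'$ whose prefix is the suffix of $w$.
By iterating, we see that the coding of $y$ begins with $w$.
Hence $\Lang\subset\Lang_N(T)$.
\end{proof}

We can now count cells by comparing volumes, as is done for the simplices of Rauzy induction \cite{Ve78}.

\begin{lemma}\label{lem:count}
There are at most $(mN)^m$ regular sets.
\end{lemma}

\begin{proof}
Let $\Lang$ be regular.
For $\lambda\in D(\Lang)$, the lengths of the cylinders of $T_{\pi,\lambda}$ form a positive circulation whose image under $\Phi$ is $\lambda$.
Since $D(\Lang)$ is open and non-empty, the linear map $\Phi$ is onto.
We can thus find $m$ simple directed cycles whose images $z_1,\ldots,z_m$ under $\Phi$ are linearly independent.
These are non-negative integer vectors, and $|z_i|$, which is the length of a simple cycle, is at most $mN$.

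Let $\lambda$ be in the interior of the cone spanned by the $z_i$, and let $\lambda^0\in D(\Lang)$.
For small $\varepsilon>0$, $\lambda-\varepsilon\lambda^0$ is still in this cone, so that $\lambda$ is the image of a positive circulation.
By Lem.\ \ref{lem:cell}, $\lambda\in D(\Lang)$.
The volume of $\{\lambda\in D(\Lang)~|~|\lambda|\leq 1\}$ is therefore at least
$$
\frac{|\det(z_1,\ldots,z_m)|}{m!\,|z_1|\cdots|z_m|}\geq\frac{1}{m!\,(mN)^m}.
$$
These sets are pairwise disjoint and lie in a simplex of volume $1/m!$.
\end{proof}

\begin{proposition}\label{prop:exponent_iet}
The family of all exchanges of $m$ intervals has exponent $m$.
\end{proposition}

\begin{proof}
There are finitely many permutations, so that we can fix $\pi$.
The case $m=1$ is trivial.
If $m\geq 2$ and $\pi$ is irreducible, we take for $\mathcal{W}_N$ the words associated with regular sets by Lem.\ \ref{lem:one_word}, and we apply Lem.\ \ref{lem:count}.
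In general, $T_{\pi,\lambda}$ is a disjoint union of irreducible exchanges of $m_1,\ldots,m_k$ intervals, with $m_1+\cdots+m_k=m$.
We then concatenate one word for each of them, in all possible ways.
This gives $O(N^{m_1}\cdots N^{m_k})=O(N^m)$ words of length $O(N)$.
\end{proof}

\subsection{Dendric shifts}

Dendric shifts are not parametrized by vectors, so that we count their Rauzy graphs directly.
We use the fact that each Rauzy graph of a dendric shift is obtained by folding the next one \cite{BDD}, in the following form.

\begin{lemma}\label{lem:fold}
If the Rauzy graphs $G_N$ and $G'_N$ of two minimal dendric shifts $T$ and $T'$ are isomorphic as unlabeled directed graphs, then $\Lang_N(T)$ and $\Lang_N(T')$ are equal up to a renaming of the letters.
\end{lemma}

\begin{proof}
Let $n\geq 1$.
Form a bipartite graph on a left and a right copy of the vertex set of $G_{n+1}$ by joining, for each edge, the left copy of its origin to the right copy of its end.
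This graph is the disjoint union of the extension graphs of the words of $\Lang_{n-1}(T)$, which are connected.
Its components thus correspond to the vertices of $G_n$.
Moreover, a vertex $w$ of $G_{n+1}$, seen as an edge of $G_n$, goes from the component of its right copy to the component of its left copy.
Hence, an isomorphism from $G_{n+1}$ to $G'_{n+1}$ induces an isomorphism from $G_n$ to $G'_n$, which acts on edges as the former acts on vertices.

By descending induction, we get bijections $\Lang_n(T)\to\Lang_n(T')$, for $1\leq n\leq N$, which commute with taking prefixes and suffixes.
They act letter by letter.
\end{proof}

\begin{proposition}\label{prop:exponent_dendric}
For $m\geq 2$, the family of minimal dendric shifts on $m$ letters has exponent $3m-4$.
\end{proposition}

\begin{proof}
In $G_N$, erase each vertex which has only one incoming and one outgoing edge, and merge these two edges.
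The resulting graph has $v$ vertices, all of degree at least $3$, and $v+m-1$ edges.
Thus $3v\leq 2(v+m-1)$, so that it has at most $3m-3$ edges.
There are finitely many such graphs.
One recovers $G_N$ by giving to each edge a positive integer length, and the sum of these lengths is $(m-1)N+1$.
There are thus $O(N^{3m-4})$ possibilities for the unlabeled graph $G_N$, hence for $\Lang_N(T)$ by Lem.\ \ref{lem:fold}.
Lem.\ \ref{lem:one_word} ends the proof.
\end{proof}

\section{Translations as factors}
\label{sec:main}

\subsection{Typical translations}

Th.\ \ref{th:cover}, together with Prop.\ \ref{prop:exponent_iet} and \ref{prop:exponent_dendric}, gives our main result:

\begin{theorem}\label{th:main}
Let $m\geq 1$ and $d\geq 1$, and let $E_{m,d}$ be the set of $\alpha\in\T^d$ whose entries all belong to $\Sp(T)$ for some exchange $T$ of $m$ intervals.
Then $\mathcal{H}^m(E_{m,d})=0$, and $E_{m,d}$ is a countable union of sets of upper box dimension at most $m$.
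The same holds for minimal dendric shifts on $m\geq 2$ letters, with the exponent $3m-4$ instead of $m$.
\end{theorem}

Since a subset of $\T^d$ with zero $\mathcal{H}^\gamma$-measure, for some $\gamma\leq d$, has zero Haar measure, we get:

\begin{corollary}\label{cor:finite}
For almost every $\alpha\in\T^d$, the following holds.
If the translation by $\alpha$ is a measurable factor of an exchange of $m$ intervals, for some invariant probability measure, then $m\geq d+1$.
If it is a measurable factor of a minimal dendric shift on $m$ letters, then $m\geq (d+5)/3$.
\end{corollary}

We can now solve the realization problem.
Recall that if the entries of $\alpha\in\T^\N$ are independent, then the translation by $\alpha$ on $\T^\N$ is ergodic and has discrete spectrum, with the group of its eigenvalues being generated by these entries.
We denote this subgroup of $\T$ by $\langle\alpha\rangle$.

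\begin{theorem}\label{th:infinite}
For almost every $\alpha\in\T^\N$, the entries of $\alpha$ are independent and, for every $m$ and every exchange $T$ of $m$ intervals, $\Sp(T)\cap\langle\alpha\rangle$ contains at most $m-1$ independent elements.
For minimal dendric shifts on $m\geq 2$ letters, the bound is $3m-5$.
The same holds for a residual set of $\alpha$, with the bounds $m$ and $3m-4$.

In particular, for almost every $\alpha$ and for a residual set of $\alpha$, the translation by $\alpha$ on $\T^\N$ is an ergodic transformation with discrete spectrum which is a measurable factor of no interval exchange and of no minimal dendric shift.
\end{theorem}

\begin{proof}
An integer matrix $A$ of rank $d$, with $d$ rows and finitely many non-zero columns, defines a continuous surjective homomorphism from $\T^\N$ to $\T^d$.
This map is open and preserves Haar measure.
The preimage of a null set is thus null, and the preimage of a meager set is meager.
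There are countably many such matrices.
With $d=1$, this shows that the entries of $\alpha$ are independent outside a null and meager set.

If $\Sp(T)\cap\langle\alpha\rangle$ contains $d$ independent elements for some exchange $T$ of $m$ intervals, then $A\alpha\in E_{m,d}$ for one of these matrices.
By Th.\ \ref{th:main}, $E_{m,m}$ is null.
Moreover, $E_{m,m+1}$ is meager, because a subset of $\T^{m+1}$ of upper box dimension at most $m$ is nowhere dense.
It remains to take the union over $m$ and $A$.
The dendric case is the same, with $d=3m-4$ and $d=3m-3$.

Finally, if the translation by $\alpha$ were a factor of $T$, then $\Sp(T)$ would contain all the entries of $\alpha$.
\end{proof}

Thus, among typical frequencies, the measurable eigenvalues of an interval exchange obey the same bound $m-1$ as its continuous eigenvalues.

\subsection{Exceptional translations}

Let us show that ``almost every'' cannot be replaced by ``every totally irrational'' in Cor.\ \ref{cor:finite}.
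We use approximation by periodic transformations, in the manner of \cite{KS}.
Closely related constructions are found in \cite{FHZ,GP}, and we give a complete proof in order to keep the paper self-contained.
Recall that the first return map of an irrational rotation to an interval is an exchange of at most three intervals, which is ergodic for the Lebesgue measure.

\begin{lemma}\label{lem:three}
Let $(h_k)_{k\geq 0}$ be integers with $h_0=1$ and $h_{k+1}\geq 2^{k+3}h_k^2$.
There is an ergodic exchange of at most three intervals which has $e(\beta)$ as an eigenvalue whenever $\beta$ is the limit of a sequence of real numbers $\beta_k\in\frac1{h_k}\Z$, defined for large $k$, such that
$$
\sum_k h_{k+1}|\beta_{k+1}-\beta_k|<\infty.
$$
\end{lemma}

\begin{proof}
Write $h_{k+1}=a_kh_k+s_k$ with $0\leq s_k<h_k$, so that $a_k\geq 2^{k+3}h_k$.
Let $(p_{-1},q_{-1})=(0,1)$, $(p_0,q_0)=(1,2)$ and
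$$
(p_{k+1},q_{k+1})=a_k(p_k,q_k)+(p_{k-1},q_{k-1}).
$$
The fractions $\rho_k=p_k/q_k$ are convergents of an irrational number $\rho$, and $|\rho_{k+1}-\rho_k|=1/(q_kq_{k+1})$.
Let $b_k=h_k/q_k$.
One has:
$$
M_k:=q_kq_{k+1}|b_{k+1}-b_k|=|q_ks_k-q_{k-1}h_k|\leq q_kh_k.
$$
Thus $|b_{k+1}-b_k|\leq b_k/a_k\leq 2^{-k-3}b_k$.
Since $b_0=1/2$, the $b_k$ stay in $[1/4,3/4]$ and tend to some $b$.
We take the first return map to $[0,b)$ of the rotation by $\rho$.
It suffices to find a measurable function $f$ of modulus $1$ on $\T$ such that, almost everywhere:
\begin{equation}\label{eq:eigen}
f(y+\rho)=e(\beta\,\mathbf{1}_{[0,b)}(y))\,f(y).
\end{equation}

Call \emph{$k$-cells} the intervals $[j/q_k,(j+1)/q_k)$.
The rotation by $\rho_k$ permutes them cyclically, and $h_k$ of them make up $[0,b_k)$.
As $h_k\beta_k\in\Z$, there is a function $f_k$ of modulus $1$, constant on $k$-cells, which satisfies \eqref{eq:eigen} with $(\rho_k,b_k,\beta_k)$ in place of $(\rho,b,\beta)$.
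To compare $f_k$ and $f_{k+1}$, consider the points
$$
y_n=n\rho_{k+1}\pm\frac{1}{2q_kq_{k+1}}=n\rho_k\pm\frac{n+1/2}{q_kq_{k+1}},\qquad 0\leq n<q_{k+1},
$$
where the sign is that of $\rho_{k+1}-\rho_k$.
There is exactly one of them in each $(k+1)$-cell.
The second expression shows that the $k$-cell of $y_{n+1}$ is the translate by $\rho_k$ of the $k$-cell of $y_n$.
It also shows that, for $M_k\leq n<q_{k+1}-M_k$, the point $y_n$ is at distance greater than $|b_{k+1}-b_k|$ from $\frac1{q_k}\Z$.
Such a point lies in $[0,b_k)$ if and only if it lies in $[0,b_{k+1})$.
In this range of indices, the quotient $f_{k+1}(y_n)/f_k(y_n)$ is therefore multiplied at each step by $1$ or by $e(\beta_{k+1}-\beta_k)$.
It stays within $2\pi q_{k+1}|\beta_{k+1}-\beta_k|$ of a constant $c_k$ of modulus $1$.

Exactly $2M_k$ indices are outside this range, and $f_k$ is constant on all the $(k+1)$-cells but at most $q_k$.
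Since $q_{k+1}\leq 4h_{k+1}$, we get:
$$
\int_\T|f_{k+1}-c_kf_k|\leq 2\pi q_{k+1}|\beta_{k+1}-\beta_k|+\frac{2(2M_k+q_k)}{q_{k+1}}
\leq 8\pi h_{k+1}|\beta_{k+1}-\beta_k|+\frac{6h_k}{a_k}.
$$
These bounds are summable.
Once multiplied by suitable constants of modulus $1$, the $f_k$ thus converge in $L^1$ to a function $f$ of modulus $1$.
Translations being continuous on $L^1$, $f$ satisfies \eqref{eq:eigen}.
\end{proof}

\begin{theorem}\label{th:example}
There is an ergodic exchange of three intervals which has infinitely many independent eigenvalues for the Lebesgue measure.
\end{theorem}

\begin{proof}
For $\beta\in\Q^d$, let $\Lambda(\beta)=\{\ell\in\Z^d~|~\ell\cdot\beta\in\Z\}$.
This lattice is dual to $\Z^d+\Z\beta$.
We say that $\beta$ is \emph{$k$-free} if $\Lambda(\beta)$ contains no $\ell$ with $0<\|\ell\|<2^k$.

Let $\beta$ be $k$-free.
Mahler's transference theorem (see \cite{Ca}) bounds the product of the first minimum of a lattice and of the last minimum of its dual in terms of $d$ only.
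Hence, $\Z^d+\Z\beta$ contains $d$ linearly independent vectors of norm $O_d(2^{-k})$.
Besides, by packing cubes of side $2^k$, we see that $\Lambda(\beta)$ has at most $5^d$ vectors of norm less than $2^{k+1}$.
A product of at most $5^d$ non-zero linear forms does not vanish on the whole of $\{0,\ldots,5^d\}^d$.
By combining our $d$ vectors with such coefficients, we thus find $v\in\Z^d+\Z\beta$ such that
$$
\|v\|\leq K_d2^{-k}
\quad\textrm{and}\quad
\ell\cdot v\neq 0\textrm{ for all }\ell\in\Lambda(\beta)\textrm{ with }0<\|\ell\|<2^{k+1},
$$
where $K_d$ depends only on $d$.

Choose integers $d_k$, with $d_0=1$ and $d_{k+1}-d_k\in\{0,1\}$, which tend to infinity slowly enough for $\sum_kK_{d_k}2^{-k}$ to be finite.
We build integers $h_k$ and $k$-free vectors $\beta_k\in\frac1{h_k}\Z^{d_k}$, starting from $h_0=1$ and $\beta_0=0$.
Given $\beta_k$, take $v_k$ as above, and $s\in\Z$ such that $v_k\in\Z^{d_k}+s\beta_k$.
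Take a large $h_{k+1}\geq 2^{k+3}h_k^2$ congruent to $-s$ modulo $h_k$, and set:
$$
\beta'=\beta_k+\frac{v_k}{h_{k+1}}\in\frac1{h_{k+1}}\Z^{d_k}.
$$
Let $\ell$ be an integer vector with $0<\|\ell\|<2^{k+1}$.
Either $\ell\cdot\beta_k\notin\Z$, or $\ell\cdot\beta_k\in\Z$ and $\ell\cdot v_k\neq 0$.
In both cases, $\ell\cdot\beta'\notin\Z$ if $h_{k+1}$ is large enough, so that $\beta'$ is $(k+1)$-free.
If $d_{k+1}=d_k$, we set $\beta_{k+1}=\beta'$.
Otherwise, we append to $\beta'$ an entry $j/h_{k+1}$.
An integer vector of norm less than $2^{k+1}$ whose last entry is non-zero rules out fewer than $2^{k+1}$ residues $j$.
For large $h_{k+1}$, some $j$ thus gives a $(k+1)$-free vector $\beta_{k+1}$.

Each entry of $\beta_k$ is defined for large $k$ and satisfies the assumption of Lem.\ \ref{lem:three}.
The limits $\alpha_1,\alpha_2,\ldots$ of these entries are therefore eigenvalues of one and the same exchange.
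Let $\ell$ be a non-zero integer sequence with finite support.
For large $k$, $\ell\cdot\beta_k$ belongs to $\frac1{h_k}\Z$ but not to $\Z$, while $\ell\cdot\alpha-\ell\cdot\beta_k=o(1/h_k)$.
Hence $\ell\cdot\alpha\notin\Z$, and the $\alpha_j$ are independent.
\end{proof}

\section{Additional remarks}
\label{sec:remarks}

The bound of Th.\ \ref{th:main} has the right order of magnitude.
Indeed, a disjoint union of $d$ rotations is an exchange of $2d$ intervals, so that $E_{2d,d}$ contains every vector with irrational entries.
For $d\geq m/2$, the Hausdorff dimension of $E_{m,d}$ thus lies between $\lfloor m/2\rfloor$ and $m$.
These exchanges are however not ergodic, and they do not have the translation of $\T^d$ as a factor.
The bound $d+1$ of Cor.\ \ref{cor:finite} is attained for $d=1$, but we have not determined the least number of intervals needed by a typical translation for $d\geq 2$.\\

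Our proof uses more than the linear complexity of each system.
What matters is that the whole family has only polynomially many languages of a given length.
For dendric shifts, this comes from the connectedness of extension graphs, which lets one Rauzy graph determine all the previous ones.\\

Last, the method says nothing about a prescribed translation.
We do not know, for instance, whether the square roots of all the prime numbers can be eigenvalues of a single interval exchange.

\end{document}
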